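\documentclass{amsart}
\usepackage{mathrsfs,url,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}_2}

\begin{document}
\subjclass[2020]{Primary 20F65; Secondary 20E32, 22D55, 46B85}

\title{Bounded orbits for finitely generated simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No countably infinite group is strongly bounded. We prove that every
countable group nevertheless embeds in a finitely generated simple
group whose isometric actions have bounded orbits on every metric space
that does not weakly contain an expander, and which has Lafforgue's
strong Banach Property (T).

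The second property comes from a general criterion, which also applies
to the Brin--Thompson groups $nV$, $n\ge 2$, and to twisted versions of
them.
\end{abstract}
\maketitle

\section{Introduction}

Following Cornulier \cite{Cor}, a group is called strongly bounded when
none of its isometric actions on metric spaces has an unbounded orbit.
Infinite symmetric groups \cite{Ber06} and powers of finite perfect
groups \cite{Cor} are examples. All infinite examples are uncountable
\cite[Remark 2.5]{Cor}. How close to this property can an infinite
finitely generated group come?

The known answers concern spaces with additional structure. Kazhdan
groups have fixed points on Hilbert spaces. Gromov's random groups have
fixed points on uniformly convex metric spaces satisfying suitable
Poincar\'e inequalities \cite{Gro,NS}. Other constructions deal with
contractible spaces of finite dimension \cite{ABJ}; see also \cite{CK}.
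In the linear setting there is Lafforgue's strong Property (T)
\cite{Laf08,Laf09}, which deals with representations of small
exponential growth. It has been established, for various classes of
Banach spaces, for higher rank groups and their lattices
\cite{Laf09,Liao,dlS,Yao} and for lattices of $\tilde A_2$-buildings
\cite{LSW}.

In Section \ref{s:thompson}, we give a criterion for strong Property (T)
with respect to all Banach spaces of nontrivial type. It involves neither
algebraic groups nor buildings. It applies to Brin's finitely presented
simple groups $nV$ for $n\ge2$, and to the twisted groups of Belk and
Zaremsky \cite{BZ}. The closest earlier result is due to Fournier-Facio,
Sauer and Schesler \cite{FSS}, who proved Kazhdan's Property (T) for
$nV$ when $n$ is large.

Section \ref{s:rings} contains the main result, Theorem \ref{main}:
\emph{every countable group embeds in a finitely generated simple group
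$G$ with strong Banach Property (T), such that every unbounded orbit of
every isometric action of $G$ weakly contains an expander}. No
convexity, completeness or dimension is assumed of the space. In
particular, $G$ has bounded orbits on every metric space that coarsely
embeds in a Hilbert space; the embedding need not be equivariant. We
know of no earlier infinite finitely generated group with this property.

\section{Expanders and strong Property (T)}

A \emph{length function} on a group $G$ is a map
$\ell:G\to[0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and
$\ell(gh)\le\ell(g)+\ell(h)$. An isometric action with a base point $o$
gives the length function $d(o,go)$. When $G$ is finitely generated,
$|g|$ denotes a word length. The symbol $\E$ denotes the uniform average
over a finite set.

\begin{defn}
An \emph{expander} is a sequence $(X_n)$ of finite connected graphs of
bounded degree, with $|X_n|\to\infty$ and Cheeger constants bounded away
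from $0$. A metric space $Y$ \emph{weakly contains} it if there are
uniformly Lipschitz maps $f_n:X_n\to Y$ such that, for every radius $r$,
$$\sup_{y\in Y}|f_n^{-1}(B(y,r))|\,/\,|X_n|\longrightarrow 0.$$
\end{defn}

\begin{rem}\label{rem:spaces}
If $Y$ weakly contains an expander, then so does every space in which
$Y$ coarsely embeds. By the Poincar\'e inequality, $L^p$ weakly contains
no expander for $1\le p<\infty$ \cite{Mat}. The same therefore holds for
all spaces that coarsely embed in some $L^p$, such as spaces of finite
asymptotic dimension.
\end{rem}

We shall use the following refinement of Gromov's construction
\cite{Gro}.

\begin{thm}[Osajda \cite{Osa}]\label{osajda}
There exist a finitely generated group $\Lambda$ and an expander $(X_n)$
such that each $X_n$ embeds isometrically in a fixed Cayley graph of
$\Lambda$.
\end{thm}

A class $\mathscr E$ of complex Banach spaces has \emph{nontrivial type}
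if there are $p>1$ and $T$ such that
$\E_{\varepsilon_i=\pm1}\|\sum\varepsilon_i\xi_i\|^p\le T\sum\|\xi_i\|^p$
for every finite family $(\xi_i)$ in every $X\in\mathscr E$.

\begin{defn}\label{def:strongT}
A finitely generated group $G$ has \emph{strong Banach Property (T)} if,
for every class $\mathscr E$ of nontrivial type, there are $\alpha,C>0$
and probability measures $m_n$ on $\{g\,|\;|g|\le Cn\}$ with the
following property. For every representation $\pi$ of $G$ on a space in
$\mathscr E$ and every $K$ such that $\|\pi(g)\|\le Ke^{\alpha|g|}$ for
all $g$, there is a projection $P$ onto the invariant vectors, with
$P\pi(g)=P$ for all $g$, and
$$\|\pi(m_n)-P\|\le CK^2e^{-\alpha n}.$$
\end{defn}

\begin{rem}\label{rem:strongT}
This quantitative form is due to de la Salle \cite{dlS}, and implies
Lafforgue's original one. It passes to quotients. It implies that every
affine isometric action on a Banach space $X$ of nontrivial type has a
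fixed point \cite{Laf09}. Indeed, such an action is the restriction to
$X\times\{1\}$ of a representation of linear growth on
$X\oplus\mathbf C$, and $P(0,1)$ is a fixed point.
\end{rem}

As in \cite{Laf09}, the analytic input is the following inequality. For
$a,w\in\{0,1\}^n=\F^n$, we write $a\cdot w=\sum a_iw_i\in\F$.

\begin{thm}[Bourgain \cite{Bou}]
If $X$ has nontrivial type, there are $q\in(1,2]$ and $M$ such that
$(\E_w\|\sum_a(-1)^{a\cdot w}\xi_a\|^2)^{1/2}\le
M(\sum_a\|\xi_a\|^q)^{1/q}$ for all $n$ and all families
$(\xi_a)_{a\in\F^n}$ in $X$.
\end{thm}

With $\theta=2^{1/q-1}<1$, this gives
\begin{equation}\label{HY}
\Bigl(\E_w\bigl\|\E_a(-1)^{a\cdot w}\xi_a\bigr\|^2\Bigr)^{1/2}
\le M\theta^n\bigl(\E_a\|\xi_a\|^2\bigr)^{1/2}.
\end{equation}
The constants $M,\theta$ can be chosen uniformly over a class of
nontrivial type, since any $\ell^2$-sum of its members has nontrivial
type. So it is enough to check Definition \ref{def:strongT} when
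$\mathscr E$ is the class of all spaces satisfying (\ref{HY}) for given
$M$ and $\theta<1$. We fix such a class. It is stable under duality,
because the matrix $((-1)^{a\cdot w})$ is symmetric.

\medskip

Let $G$ be finitely generated and $\alpha>0$. Call $c:G\to\mathbf C$ an
\emph{$\alpha$-coefficient} if there are $X\in\mathscr E$ and maps
$\xi:G\to X$, $\eta:G\to X^*$ such that, for all $g,h$,
$$c(gh)=\langle\eta(g),\xi(h)\rangle,\qquad
\|\xi(g)\|\le e^{\alpha|g|},\qquad\|\eta(g)\|\le e^{\alpha|g|}.$$
For $f\in\mathbf C[G]$, let $\|f\|_\alpha$ be the supremum of
$|\sum f(g)c(g)|$ over all $\alpha$-coefficients, and set
$\check f(g)=f(g^{-1})$. The seminorm $\|\cdot\|_\alpha$ is
non-decreasing in $\alpha$. By translating $\xi,\eta$, respectively
exchanging their roles, we get
\begin{equation}\label{norm}
\|gfh\|_\alpha\le e^{\alpha(|g|+|h|)}\|f\|_\alpha\quad(g,h\in G),
\qquad\|\check f\|_\alpha=\|f\|_\alpha.
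\end{equation}

\begin{defn}
Consider elements of $\mathbf C[G]$ depending on an integer $n\ge1$, and
possibly on other parameters; all estimates are understood to be uniform
in these parameters. We say that $f$ is \emph{short} if it has
$\ell^1$-norm $O(1)$ and is supported on elements of length $O(n)$. We
write $f\approx f'$ if $\|f-f'\|_\alpha=O(e^{-\alpha n})$ for some fixed
$\alpha>0$.
\end{defn}

Using (\ref{norm}) and decreasing $\alpha$, we see that $\approx$ is an
equivalence relation. It is preserved by multiplying on either side by a
short element, by $f\mapsto\check f$, by averaging over parameters, and
by summing over $O(n)$ values of the parameters.

\begin{lem}\label{calculus}
1) If $x_a$ and $y_w$ are short, where $a,w\in\F^n$, then
$$\E_{a,w}(-1)^{a\cdot w}y_wx_a\approx0.$$

2) Let $\varphi$ be an endomorphism of $G$, and suppose that
$\varphi(g)f\approx f$ for each $g$ in a finite generating subset. Then
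$\varphi(g)f\approx f$ whenever $g\in G$ is short.
\end{lem}
\noindent\textbf{Proof}:~1) Suppose that $x_a,y_w$ are supported on
elements of length at most $Dn$. Given an $\alpha$-coefficient, extend
$\xi$ and $\eta$ linearly. By (\ref{HY}) and the Cauchy--Schwarz
inequality,
$$\bigl|\E_w\bigl\langle\eta(y_w),\E_a(-1)^{a\cdot w}\xi(x_a)
\bigr\rangle\bigr|=O(\theta^ne^{2\alpha Dn}).$$
This is $O(e^{-\alpha n})$ if $\alpha$ is small enough.

2) The hypothesis also holds for the inverses of the generators. Write
$g=g_1\cdots g_k$ as a word of length $k=O(n)$. Then
$(\varphi(g)-1)f=\sum_i\varphi(g_1\cdots g_{i-1})(\varphi(g_i)-1)f
\approx0$.~$\blacksquare$

\begin{prop}\label{reduction}
Suppose that, for every class $\mathscr E$ as above, there are short
probability measures $m_n$ such that $gm_n\approx m_n$ for each fixed
$g\in G$. Then $G$ has strong Banach Property (T).
\end{prop}
\noindent\textbf{Proof}:~By 2) of Lemma \ref{calculus}, if $\mu$ is a
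short probability measure, then $\mu m_n\approx m_n$ and
$\mu m_{n+1}\approx m_{n+1}$. Applying $f\mapsto\check f$, we also have
$\check m_n\mu\approx\check m_n$. Hence
$$m_n\approx\check m_nm_n\approx\check m_n\approx\check m_nm_{n+1}
\approx m_{n+1}.$$
Choose $\alpha$ such that $m_{n+1}-m_n$, $gm_n-m_n$ and $m_ng-m_n$ have
seminorm $\|\cdot\|_\alpha=O(e^{-\alpha n})$, for all $g$ in a finite
generating subset. If $\pi$ and $K$ are as in Definition
\ref{def:strongT}, then $\|\pi(f)\|\le K^2\|f\|_\alpha$ for all $f$. So
$\pi(m_n)$ converges at the required rate to an operator $P$ with
$\pi(g)P=P\pi(g)=P$. Since $P$ fixes the invariant vectors, it is a
projection onto them.~$\blacksquare$

\section{Groups of Thompson type}\label{s:thompson}

A \emph{Leavitt family} in a nonzero unital ring $R$ consists of elements
$s_0,s_1,t_0,t_1$ with $t_is_j=\delta_{ij}$ and $s_0t_0+s_1t_1=1$. For a
binary word $u=u_1\cdots u_n$, of length $|u|=n$, set
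$s_u=s_{u_1}\cdots s_{u_n}$ and $t_u=t_{u_n}\cdots t_{u_1}$. Define
endomorphisms $\varphi_u$ of the group $R^\times$, and $\psi$ of the ring
$R$, by
$$\varphi_u(g)=1+s_u(g-1)t_u,\qquad\psi(r)=s_0rt_0+s_1rt_1.$$
Two words are \emph{incomparable} if neither is a prefix of the other. In
this case the images of $\varphi_u$ and $\varphi_v$ commute. We have
$\varphi_u\varphi_v=\varphi_{uv}$ for all $u,v$, and
$\psi^n(g)=\prod_{|w|=n}\varphi_w(g)$.

For $g\in R^\times$, we write $g:u\to v$ if $gs_u=s_v$ and $t_vg=t_u$.
Such relations can be composed and inverted. They imply
$$g:uw\to vw\qquad\text{and}\qquad g\varphi_u(h)g^{-1}=\varphi_v(h).$$
The units $g$ with $g:1\to1$ are exactly those in $\varphi_0(R^\times)$.

The elements $\sum_is_{v_i}t_{u_i}$, where $(u_i)$ and $(v_i)$ are finite
maximal families of pairwise incomparable words, form a copy of
Thompson's simple group $V$ in $R^\times$. Given two nonempty words
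$u,v$, some $g\in V$ satisfies $g:u\to v$.

\begin{thm}\label{criterion}
Let $R$ be a ring with a Leavitt family, and let $G$ be a finitely
generated subgroup of $R^\times$. Suppose that
\begin{itemize}
\item[(a)] $G=\langle V,\varphi_0(G)\rangle$, and $G$ is generated by
involutions;
\item[(b)] there is $\beta\in G$ with $\beta^{-1}v\beta=\psi(v)$ for all
$v\in V$;
\item[(c)] $|\psi^n(g)|=O(n)$ for each fixed $g\in G$.
\end{itemize}
Then $G$ has strong Banach Property (T).
\end{thm}

\begin{rem}
By (a), $G$ is stable under $\psi$ and all $\varphi_u$. Condition (c)
says that the product of $2^n$ commuting copies of $g$ has length
$O(n)$. The group $V$ itself satisfies (a), and does not even have
Property (T).
\end{rem}

We begin with some length estimates, which do not use (c).

\begin{lem}\label{lengths}
Let $G\le R^\times$ be finitely generated and satisfy (a) and (b).

1) For each nonempty word $u$ there is $c_u\in V$ with $c_u:1\to u$ and
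$|c_u|=O(|u|)$. Moreover $|\varphi_u(g)|=O(|u|+|g|)$ for $g\in G$.

2) The element $\rho_n\in V$ such that $\rho_n:wb\to bw$ for $|w|=n$,
$|b|=1$, has length $O(n)$.

3) For each nonzero $a\in\F^n$ there is $\lambda_a\in V$ of length
$O(n)$ which permutes the words of length $n$, sending each $w$ to a
word with first letter $a\cdot w$.

4) The set $G_1=\{g\in G\,|\;|\psi^n(g)|=O(n)\}$ is a subgroup containing
$V$. For fixed $g\in G_1$ we have $|\psi^n(\varphi_u(g))|=O(1+n+|u|)$;
in particular $\varphi_u(G_1)\subseteq G_1$.
\end{lem}
\noindent\textbf{Proof}:~1) Take $c_1=1$, choose $c_0,c_{10},c_{11}$, and
set $c_{ub}=c_uc_{1b}$ for each letter $b$. The last assertion follows
from $\varphi_u(g)=c_u\varphi_1(g)c_u^{-1}$, since the endomorphism
$\varphi_1$ of $G$ is Lipschitz.

2) By (b), $\psi^i(v)=\beta^{-i}v\beta^i$ for $v\in V$. So if
$v_0,\dots,v_m\in V$ are permutations of the four words of length $2$,
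then
\begin{equation}\label{sweep}
v_0\psi(v_1)\cdots\psi^m(v_m)=v_0\beta^{-1}v_1\beta^{-1}\cdots v_m\beta^m
\end{equation}
has length $O(m+1)$. This applies to
$\rho_n=\rho_1\psi(\rho_1)\cdots\psi^{n-1}(\rho_1)$.

3) We define $\lambda_a$ by induction on $n$. Write $a=(a_1,a')$. If
$a'=0$, take $\lambda_a=1$. Otherwise take
$\lambda_a=v_0\psi(\lambda_{a'})$, where $v_0$ acts on the first two
letters by $(b,b')\mapsto(a_1b+b',b)$. Thus $\lambda_a$ has the form
(\ref{sweep}) with $m<n$.

4) Clearly $G_1$ is a subgroup, and $|\psi^n(v)|\le|v|+2n|\beta|$ for
$v\in V$. For nonempty $u$, the element $\psi^n(\varphi_u(g))$ is the
conjugate by $\psi^n(c_u)$ of
$\psi^n(\varphi_1(g))=\rho_n^{-1}\varphi_1(\psi^n(g))\rho_n$.~$\blacksquare$

\medskip

The next lemma is the main step. For each generator we average over a
finite abelian $2$-group, and we arrange that these groups commute with
one another.

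\begin{lem}\label{relative}
Under the hypotheses of Theorem \ref{criterion}, there is a short
probability measure $q$ such that $hq\approx q$ whenever $h\in G$ is
short and $h:1\to1$.
\end{lem}
\noindent\textbf{Proof}:~Let $g_1,\dots,g_r$ be involutions generating
$G$. Let $u$ range over the words of length $rn$, which we cut into $r$
blocks $u^1,\dots,u^r\in\F^n$. Let $u[i,w]$ be the word obtained by
replacing the block $u^i$ by $w$. For $A\subseteq\F^n$, set
$$T_{i,u}(A)=\prod_{w\in A}\varphi_{u[i,w]}(g_i).$$
This does not depend on $u^i$, and it is a homomorphism from the subsets
of $\F^n$, under symmetric difference, to $G$. Define
$$D_{i,u}=T_{i,u}(\F^n),\quad D'_{i,u}=T_{i,u}(\F^n-\{u^i\}),\quad
H_{i,u,a}=T_{i,u}(\{w\,|\;a\cdot w=1\}).$$

These elements are short. Indeed, write $u=u'u^iu''$ and
$g=\varphi_{u''}(g_i)$. Then $D_{i,u}=\varphi_{u'}(\psi^n(g))$ and
$D'_{i,u}=D_{i,u}\varphi_u(g_i)$. Moreover $H_{i,u,0}=1$, while
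$$H_{i,u,a}=\varphi_{u'}\bigl(\lambda_a^{-1}\,
\varphi_1(\psi^{n-1}(g))\,\lambda_a\bigr)\qquad(a\ne0).$$
So Lemma \ref{lengths} and (c) apply.

Now consider the short probability measures
$$P_{i,u}=\tfrac12(1+D'_{i,u})\;\E_a\bigl(H_{i,u,a}D_{i,u}^{\,a\cdot u^i}\bigr),
\qquad p=\E_u\bigl(c_u^{-1}P_{1,u}\cdots P_{r,u}\bigr).$$
We have $H_{i,u,a}D_{i,u}^{\,a\cdot u^i}=T_{i,u}(\{w\,|\;a\cdot w\neq a\cdot
u^i\})$. So $P_{i,u}$ only involves the elements $\varphi_v(g_i)$ for
which $v$ differs from $u$ in the $i$-th block and in no other. It
follows that $P_{1,u},\dots,P_{r,u}$ commute with one another and with
$\varphi_u(G)$.

Fix $i$. Since $\varphi_u(g_i)=D_{i,u}D'_{i,u}$ is a product of commuting
involutions, we have
$(1-\varphi_u(g_i))(1+D'_{i,u})=(1-D_{i,u})(1+D'_{i,u})$. Therefore
$$(1-\varphi_u(g_i))P_{i,u}=\tfrac12(1+D'_{i,u})\;
\E_a(-1)^{a\cdot u^i}H_{i,u,a}(1-D_{i,u}).$$
Using $\varphi_1(g_i)c_u^{-1}=c_u^{-1}\varphi_u(g_i)$, we obtain
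$(1-\varphi_1(g_i))p=\E_{u,a}(-1)^{a\cdot u^i}y_ux_{u,a}$, where
$$y_u=\tfrac12\,c_u^{-1}\Bigl(\prod_{j\ne i}P_{j,u}\Bigr)(1+D'_{i,u}),
\qquad x_{u,a}=H_{i,u,a}(1-D_{i,u}).$$
Both are short, $y_u$ does not depend on $a$, and $x_{u,a}$ does not
depend on $u^i$. Apply 1) of Lemma \ref{calculus} to the variables
$a,u^i$, and then average over the other blocks. This gives
$\varphi_1(g_i)p\approx p$. By 2) of the same lemma,
$\varphi_1(h)p\approx p$ whenever $h\in G$ is short.

Finally, fix $k\in V$ with $k:0\to10$, and set $q=k^{-1}p$. If
$h:1\to1$, then $h=\varphi_0(h')$ for some unit $h'$, so that
$khk^{-1}=\varphi_{10}(h')=\varphi_1(h)$. If moreover $h\in G$ is short,
then $hq=k^{-1}\varphi_1(h)p\approx q$.~$\blacksquare$

\medskip

\noindent\textbf{Proof} of Theorem \ref{criterion}. Let $u,v$ be nonempty
words of length $O(n)$, and let $g\in G$ be short. Applying Lemma
\ref{relative} to $c_v^{-1}gc_u$, we get
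\begin{equation}\label{move}
gc_uq\approx c_vq\qquad\text{if }g:u\to v.
\end{equation}
For a fixed nonempty word $u$, consider the short probability measure
$$m(u)=\E_{|w|=n}\,c_{uw}\,q.$$
By (\ref{move}), if $g\in G$ is fixed and $g:u\to v$, then
$gm(u)\approx m(v)$.

We claim that $m(u)\approx m(v)$ for any two fixed incomparable words
$u,v$. For $a\in\F^n$, let $\tau_a\in V$ exchange $uw$ and $vw$ for all
$w$ with $a\cdot w=1$, and be the identity elsewhere. For $a\neq0$, this
is the conjugate of the fixed transposition of $u1$ and $v1$ by
$(\varphi_u(\lambda_a)\varphi_v(\lambda_a))^{-1}$. So $\tau_a$ is short.
Set $d_w=(c_{uw}-c_{vw})q$. By (\ref{move}),
$\tau_ad_w\approx(-1)^{a\cdot w}d_w$. Hence, by 1) of Lemma
\ref{calculus},
$$m(u)-m(v)=\E_wd_w\approx\E_{a,w}(-1)^{a\cdot w}\tau_ad_w\approx0.$$
This proves the claim.

Words with distinct first letters are incomparable, so $m(u)\approx m(1)$
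for every fixed nonempty $u$. Each $g\in V\cup\varphi_0(G)$ satisfies
$g:u\to v$ for some nonempty $u,v$, and so $gm(1)\approx m(1)$. By (a),
this holds for every $g\in G$, and Proposition \ref{reduction}
applies.~$\blacksquare$

\medskip

We give a first application. Let $\Gamma$ be a group of permutations of a
countable set $S$, and let $Z=(\{0,1\}^{\mathbf N})^S$. Let
$\sigma^i_w:Z\to Z$ insert the prefix $w$ in the coordinate $i\in S$. A
\emph{brick} is the image of a composition of such insertions. The group
$\Gamma$ acts on $Z$ by permuting the coordinates, with
$\gamma\sigma^i_w=\sigma^{\gamma i}_w\gamma$. The \emph{twisted
Brin--Thompson group} $SV_\Gamma$ consists of the homeomorphisms of $Z$
which, on each piece of some finite partition into bricks, have the form
$\sigma'\gamma\sigma^{-1}$, with $\gamma\in\Gamma$ and $\sigma,\sigma'$
compositions of insertions. For $|S|=n$ and $\Gamma=1$, this is Brin's
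group $nV$ \cite{Brin}, which is of type $\mathrm F_\infty$ \cite{FMWZ}.

By \cite{BZ}, $SV_\Gamma$ is simple. If $\Gamma$ is finitely generated
and has finitely many orbits in $S$, then $SV_\Gamma$ is finitely
generated and $\Gamma$ is quasi-isometrically embedded in it. Moreover,
the domain and range partitions of any element can be chosen
\emph{dyadic}, that is, obtained by successive halvings of bricks
\cite[Lemma 2.2]{BZ}.

\begin{cor}\label{brin}
The group $nV$ has strong Banach Property (T) for every $n\ge2$. So does
$SV_\Gamma$ if $|S|\ge3$ and $\Gamma$ is finitely generated with finitely
many orbits in $S$. In particular, every finitely generated group embeds
quasi-isometrically in a finitely generated simple group with strong
Banach Property (T).
\end{cor}
\noindent\textbf{Proof}:~Let $G=SV_\Gamma$ be one of these groups, and
fix a coordinate $o\in S$. Let $R$ be the endomorphism ring of a vector
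space with basis $Z$. Let $s_b$ be induced by $\sigma^o_b$, and $t_b$ by
its inverse, extended by $0$ on the other half of $Z$. Then
$\varphi_u(g)$ is the copy of $g$ supported on $\sigma^o_u(Z)$, and
$\psi^n(g)$ is characterized by $\psi^n(g)\sigma_w^o=\sigma_w^og$ for
$|w|=n$.

Call \emph{swap} an involution of $G$ which exchanges two disjoint clopen
sets and is the identity elsewhere. Swaps generate a normal subgroup,
hence generate $G$. By cutting the clopen sets, every swap is a product
of swaps each supported in two of the four sets $\sigma_u^o(Z)$, $|u|=2$.
Such a swap is conjugate under $V$ to an element of $\varphi_0(G)$. This
proves (a).

Define $\beta_{ij}\in G$ by $\beta_{ij}\sigma^i_b=\sigma^j_b$ for
$b=0,1$. For $j\ne o$, the group $V$ commutes with $\sigma^j_b$, so
$\beta=\beta_{oj}$ satisfies (b).

It remains to show that $G_1=G$, in the notation of Lemma \ref{lengths}.
For $j\neq o$ we have $\psi^n(\beta_{oj})=\beta_{oj}\rho_n$, so
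$\beta_{oj}\in G_1$. Let $\gamma\in\Gamma$. If $\gamma o=o$, then
$\psi^n(\gamma)=\gamma$. Otherwise, set $i=\gamma o$ and pick
$j\in S-\{o,i\}$. The element $\beta_{ij}^n$ moves a prefix of length $n$
from the coordinate $i$ to the coordinate $j$, and reverses it. So
$\psi^n(\gamma)=\beta_{jo}^n\beta_{ij}^n\gamma$. Thus
$\Gamma\subseteq G_1$.

Consider a dyadic partition, with bricks parametrized by compositions of
insertions $\sigma_1,\dots,\sigma_m$. We claim that there are $h\in G_1$
and words $u_l$ with $h\sigma^o_{u_l}=\sigma_l$ for all $l$. This is
clear for $m=1$. Otherwise, suppose that the first halving is along the
coordinate $j$, and let $h_0,h_1$ be given by induction for the two
halves. Then $h=\beta_{oj}\varphi_0(h_0)\varphi_1(h_1)$ works, where
$\beta_{oo}=1$. Now let $g\in G$, and let $h,h'$ correspond to its domain
and range partitions. Then
$h'^{-1}gh=v\prod_l\varphi_{u_l}(\gamma_l)$ with $v\in V$ and
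$\gamma_l\in\Gamma$. Hence $g\in G_1$, which proves (c).

For the last assertion, take $S=\Gamma\times\{1,2,3\}$.~$\blacksquare$

\section{Units of purely infinite rings}\label{s:rings}

\begin{thm}\label{main}
Every countable group embeds in an infinite, finitely generated simple
group $G$ with the following properties.

1) If $G$ acts isometrically on a metric space, then every unbounded
orbit weakly contains an expander.

2) $G$ has strong Banach Property (T).
\end{thm}

\begin{rem}
By Remarks \ref{rem:spaces} and \ref{rem:strongT}, $G$ has bounded orbits
on every metric space that coarsely embeds in some $L^p$ with $p<\infty$,
and a fixed point on every Banach space of nontrivial type. The Cayley
graph of an infinite finitely generated group satisfying 1) must weakly
contain an expander, so an input such as Theorem \ref{osajda} cannot be
avoided.
\end{rem}

The plan is to express every element of $G$ as a word of bounded length
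in a few constants and in elements whose lengths are controlled by the
expander. Coding functions by words of bounded length is the idea behind
the uncountable strongly bounded groups of Shelah \cite{She} and of
Corson and Shelah \cite{CS}; compare also Muranov's boundedly generated
groups \cite{Mur}. Here the code has to cover the group generated by the
constants themselves. We achieve this in a ring, and return to groups
through bounded generation by elementary matrices, in the spirit of
\cite{Sha}.

Let $L$ be the $\F$-algebra presented by a Leavitt family
$s_0,s_1,t_0,t_1$. The algebra $L\otimes L$ is generated by two commuting
Leavitt families $s_b,t_b$ and $s'_b,t'_b$. The notation
$V,\varphi_u,\psi$ always refers to the first one.

\begin{lem}\label{ring}
Let $\Gamma$ be a finitely generated group, and let $(F_n)_{n\ge1}$ be
pairwise disjoint, nonempty finite subsets of $\Gamma$. Let
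$\langle z\rangle$ be infinite cyclic. There exist an $\F$-algebra $R$
containing $\F[\Gamma\times\langle z\rangle]$ and $L\otimes L$ as unital
subalgebras, elements $x,y\in R$, and generators $r_1,\dots,r_d$ of $R$,
such that:

1) for every $r\in R$, there is $n$ such that $x\gamma y=r$ for all
$\gamma\in F_n$;

2) $xz^{2dn+i}y=\psi^n(r_i)$ for all $n\ge0$ and $1\le i\le d$;

3) for every nonzero $r\in R$, there are $p,q\in R$ with $prq=1$.
\end{lem}
\noindent\textbf{Proof}:~Let $\Sigma$ consist of a finite symmetric
generating subset of $\Gamma$, together with $z^{\pm1}$. Let $\Sigma'$
consist of the eight generators of $L\otimes L$. Let $r_1,\dots,r_d$ be
the letters of $\Sigma\sqcup\Sigma'\sqcup\{x,y\}$, and let $Q$ be the
free $\F$-algebra on these and on further letters $p_j,q_j$ ($j\ge1$).
Well-order the letters, and order the words by length, then
lexicographically.

We define $R$ as the quotient of $Q$ by rewriting rules, each of which
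replaces a word by a sum of smaller words. By Bergman's Diamond Lemma
\cite[Theorem 1.2]{Ber78}, the irreducible words form a basis of the
quotient if and only if all ambiguities, that is, all overlaps and
inclusions of left-hand sides, are resolvable.

\emph{First rules.} Call a word in $\Sigma$ \emph{normal} if its value in
$\F[\Gamma\times\langle z\rangle]$ is not a sum of values of smaller
words in $\Sigma$. Subwords of normal words are normal, and the normal
words form a basis. Rewrite every other word in $\Sigma$ in this basis.
Do the same for $\Sigma'$ and $L\otimes L$. Each ambiguity among these
rules involves only one of the two alphabets, so it is resolvable. Every
$\gamma\in\Gamma\times\langle z\rangle$ is the value of a unique normal
word $\bar\gamma$, whose length is $|\gamma|$.

\emph{Second rules.} For every $\gamma\in\Gamma\times\langle z\rangle$,
add the rule
$$x\bar\gamma y\to W(\gamma),$$
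where $W(\gamma)\in Q$ has degree at most $|\gamma|$ and is chosen as
follows. Since $\min_{\gamma\in F_n}|\gamma|\to\infty$, we can make $W$
constant on each $F_n$, in such a way that every element of the countable
set $Q$ is one of these constants. We set
$W(z^{2dn+i})=\sum_{|w|=n}s_wr_it_w$, which has degree $2n+1$. Elsewhere
we set $W=0$.

\emph{Third rules.} List $Q$ as $f_1,f_2,\dots$, with repetitions allowed,
so that $f_j$ involves no letter $p_i,q_i$ with $i\ge j$. We proceed by
induction on $j$. If $f_j$ is nonzero and irreducible for all the rules
introduced so far, let $w_j$ be its largest word, and add the rule
$$p_jw_jq_j\to1+p_j(f_j+w_j)q_j.$$

The second and third rules create no ambiguity. Indeed, the words
$x\bar\gamma y$ neither overlap nor properly contain one another. The
letters $x,y$ do not occur in the first rules, and $\bar\gamma$ is
normal. Likewise, the letters $p_j,q_j$ occur neither in $w_j$ nor in any
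earlier left-hand side, and $w_j$ contains no earlier left-hand side.

So the irreducible words form a basis of $R$, and the two given algebras
embed in $R$. Assertions 1) and 2) hold by the choice of $W$, and 1)
shows that $r_1,\dots,r_d$ generate $R$. Finally, a nonzero $r\in R$ is
represented by a nonzero irreducible element $f_j$, and then
$p_jrq_j=1$.~$\blacksquare$

\medskip

For incomparable words $u,v$ and $r\in R$, set $e_{u,v}(r)=1+s_urt_v$.
Under the isomorphism $R\simeq\mathrm M_{2^n}(R)$ given by
$r\mapsto(t_urs_v)_{|u|=|v|=n}$, the elements $e_{u,v}(r)$ with
$|u|=|v|=n$ are the elementary matrices. They are additive in $r$, so
have square $1$. For pairwise incomparable $u,v,w$,
\begin{equation}\label{steinberg}
[e_{u,w}(r),e_{w,v}(r')]=e_{u,v}(rr').
\end{equation}
Let $\Omega$ be the set of all $e_{u,v}(r)$ with $|u|=|v|=2$. Note that
$e_{0,1}(r)$ and $e_{1,0}(r)$ belong to $\Omega^4$. Fix $k\in V$ with
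$k:0\to00$.

The following lemma combines Gaussian elimination in purely infinite
simple rings, as in \cite{AGP}, with a standard way of compressing
products of commutators, as in \cite{BIP}.

\begin{lem}\label{bounded}
Let $R$ be as in Lemma \ref{ring}, and $H=[R^\times,R^\times]$. Then
$$H=\Omega^{12}\,k^{-2}\,\Omega^{48}\,k^2\,\Omega^{8}.$$
\end{lem}
\noindent\textbf{Proof}:~We have $\Omega\subseteq H$ by
(\ref{steinberg}), and $V\subseteq H$ since $V$ is perfect. Conversely,
let $g\in H$, and view it as a matrix
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in
\mathrm M_2(R)$. If $a=0$, then $c\neq0$. So, after at most one row
operation, $a\ne0$. Choose $p,q$ with $paq=1$. The lower right entry of
$e_{1,0}(\lambda p)\,g\,e_{0,1}(q\mu)$ is
$$(\lambda+cq)(\mu+pb)+d+cqpb,$$
which equals $1$ for $\lambda=1+cq$ and a suitable $\mu$. One more row
operation and one more column operation make the matrix diagonal. Thus
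$g\in\Omega^{12}g'\Omega^8$, where $g'\in H\cap\varphi_0(R^\times)$. Note
that $\varphi_w(g')$ is conjugate to $g'$ for every nonempty word $w$,
and that $\varphi_{00}(g')=k^2g'k^{-2}$.

We claim that $g'$ is a product of two commutators in $R^\times$. Write
$g'=\kappa_1\cdots\kappa_m$ as a product of commutators, and set
$h_i=\kappa_1\cdots\kappa_i$. Choose distinct nonempty words
$w_1,\dots,w_m$ of equal length, and write $(a_1,\dots,a_m)$ for
$\prod_i\varphi_{w_i}(a_i)$. Set
$$A=(h_1,\dots,h_{m-1},1),\quad A'=(1,h_1,\dots,h_{m-1}),\quad
B=(\kappa_1,\dots,\kappa_m).$$
Then $B$ is a commutator. So is $A'A^{-1}$, because a cyclic permutation
of the $w_i$ conjugates $A$ to $A'$. Since
$(A'A^{-1})(ABA^{-1})=(1,\dots,1,g')=\varphi_{w_m}(g')$, the claim
follows.

If $a$ is a unit and $u\neq v$ have length $2$, then
$$\varphi_u(a)\varphi_v(a^{-1})=e_{u,v}(a)\,e_{v,u}(a^{-1})\,e_{u,v}(a)\,
e_{u,v}(1)\,e_{v,u}(1)\,e_{u,v}(1)\in\Omega^6.$$
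Hence, for all units $a,b$,
$$\varphi_{00}([a,b])=[\varphi_{00}(a)\varphi_{01}(a^{-1}),\,
\varphi_{00}(b)\varphi_{10}(b^{-1})]\in\Omega^{24}.$$
By the claim, $k^2g'k^{-2}=\varphi_{00}(g')\in\Omega^{48}$.~$\blacksquare$

\begin{thm}\label{transfer}
Let $\Delta$ be a countable group, and let $(F_n)_{n\ge1}$ be pairwise
disjoint, nonempty finite subsets of $\Delta$. Then $\Delta$ embeds in a
finitely generated simple group $G$ with strong Banach Property (T), such
that a length function $\ell$ on $G$ is bounded as soon as
\begin{equation}\label{supmin}
\sup_n\,\min_{\gamma\in F_n}\ell(\gamma)<\infty.
\end{equation}
\end{thm}
\noindent\textbf{Proof}:~By a theorem of Hall \cite{Hall}, $\Delta$
embeds in a finitely generated simple group $\Gamma$, which is infinite,
hence perfect. Take $R$ as in Lemma \ref{ring}, and
$H=[R^\times,R^\times]$. We embed $\Gamma$ in $H$ by
$\iota=\varphi_{00}$. By Lemma \ref{bounded} and (\ref{steinberg}), $H$
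is generated by $k$ and the finitely many $e_{u,v}(r)\in\Omega$ with
$r\in\{1,r_1,\dots,r_d\}$.

For $r\in R$ and $\gamma\in\Gamma$, we have
\begin{equation}\label{code}
e_{01,11}(xry)=\bigl[[e_{01,00}(x),e_{00,10}(r)],\,e_{10,11}(y)\bigr],
\end{equation}
\begin{equation}\label{conj}
e_{00,10}(\gamma)=\iota(\gamma)\,e_{00,10}(1)\,\iota(\gamma)^{-1}.
\end{equation}
Moreover, every $e_{u,v}(r)\in\Omega$ is conjugate to $e_{01,11}(r)$ by
one of the $24$ permutations of the words of length $2$. So, for every
length function $\ell$ on $H$, there is a constant $C$ such that
$$\ell(e_{u,v}(x\gamma y))\le8\,\ell(\iota(\gamma))+C
\qquad(\gamma\in\Gamma,\ u\ne v,\ |u|=|v|=2).$$
If $\ell\circ\iota$ satisfies (\ref{supmin}), then $\ell$ is bounded on
$\Omega$ by 1) of Lemma \ref{ring}, and so on $H$ by Lemma
\ref{bounded}.

We next check the hypotheses of Theorem \ref{criterion} for $H$. Clearly
$\varphi_0(H)\subseteq H$. The group $H$ is generated by $V$ and
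$\Omega$, hence by involutions. Each element of $\Omega$ is conjugate
under $V$ to some $e_{00,01}(r)=\varphi_0(e_{0,1}(r))\in\varphi_0(H)$.
This gives (a).

The unit $\beta=s'_0t_0+s'_1t_1$ has inverse $s_0t'_0+s_1t'_1$, and
satisfies $\beta^{-1}v\beta=\psi(v)$ for $v\in V$. The two commuting
Leavitt families define a homomorphism $2V\to R^\times$, in the same way
as one family defines a copy of $V$, and $\beta$ lies in its image. Since
$2V$ is perfect, $\beta\in H$. This gives (b).

For (c), it suffices by Lemma \ref{lengths} to treat the generators
$e_{u,v}(r)$. The element $\psi(\rho_n)\rho_n$ has length $O(n)$ and
sends $wu$ to $uw$, for $|w|=n$ and $|u|=2$. So it conjugates
$\psi^n(e_{u,v}(r))$ to $e_{u,v}(\psi^n(r))$. This settles the case
$r=1$. Now $\zeta=\varphi_{00}(z)\varphi_{01}(z^{-1})$ belongs to $H$,
and $e_{00,10}(z^m)=\zeta^me_{00,10}(1)\zeta^{-m}$ has length $O(m)$. By
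(\ref{code}) and 2) of Lemma \ref{ring}, $e_{u,v}(\psi^n(r_i))$ has
length $O(n)$. Thus $H$ has strong Banach Property (T).

Finally, being nontrivial and finitely generated, $H$ has a simple
quotient $G=H/N$, which inherits both properties. It remains to see that
$\Gamma$ embeds in $G$. Otherwise $\iota(\Gamma)\subseteq N$, since
$\Gamma$ is simple. By (\ref{code}) and (\ref{conj}), the image of
$e_{01,11}(x\gamma y)$ in $G$ is then independent of $\gamma\in\Gamma$.
As $x\gamma y$ takes every value in $R$, including $0$, we get
$\Omega\subseteq N$. By Lemma \ref{bounded}, $N=H$, a
contradiction.~$\blacksquare$

\medskip

\noindent\textbf{Proof} of Theorem \ref{main}. Let $\Lambda$ and
$X_n\subseteq\Lambda$ be as in Theorem \ref{osajda}, and let $\delta_n$
be the diameter of $X_n$. Passing to a subsequence indexed by $n\ge0$, we
can suppose that, for $n\ge1$, balls of radius $\delta_{n-1}$ in
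$\Lambda$ have fewer than $|X_n|/n$ elements. Then $(\delta_n)$ is
increasing, and the sets
$$F_n=\{a^{-1}b\;|\;a,b\in X_n,\ d_\Lambda(a,b)>\delta_{n-1}\}\qquad(n\ge1)$$
are nonempty and pairwise disjoint. Let $\Delta$ be the direct product of
$\Lambda$ with the given countable group, and let $G$ be given by Theorem
\ref{transfer}. It is infinite and satisfies 2).

Let $G$ act isometrically on a metric space, with an unbounded orbit
$Go$, and set $\ell(g)=d(o,go)$. Then (\ref{supmin}) fails, so
$\min_{F_n}\ell\to\infty$ along some subsequence. The maps
$f_n:X_n\to Go$, $a\mapsto ao$, are uniformly Lipschitz. If
$\min_{F_n}\ell>2r$, then the preimage under $f_n$ of a ball of radius
$r$ has diameter at most $\delta_{n-1}$, and so has fewer than $|X_n|/n$
elements. Thus $Go$ weakly contains this subsequence of
$(X_n)$.~$\blacksquare$

\medskip

Strongly bounded groups have a fixed point on every complete
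$\mathrm{CAT}(0)$ space. Theorem \ref{main} does not give this, and we do
not know whether an infinite finitely generated group can have this
property. However, Theorem \ref{transfer} reduces the problem to one that
looks weaker. Call an isometric action \emph{proper} if
$\{g\,|\;d(o,go)\le r\}$ is finite for every $r$.

\begin{cor}
Exactly one of the following holds.

1) Every countable group acts properly on some complete $\mathrm{CAT}(0)$
space.

2) There is an infinite, finitely generated simple group all of whose
isometric actions on nonempty complete $\mathrm{CAT}(0)$ spaces have a
fixed point.
\end{cor}
\noindent\textbf{Proof}:~The two statements are clearly incompatible.
Suppose that 1) fails. Then it fails for some finitely generated group
$\Delta$. Let $\mathscr L$ be the set of length functions
$\ell\le|\cdot|$ on $\Delta$ that come from actions on complete
$\mathrm{CAT}(0)$ spaces. Taking ultralimits shows that $\mathscr L$ is
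compact for pointwise convergence.

Suppose that, for each $j\ge1$, some $\ell_j\in\mathscr L$ is at least
$4^j$ outside a finite set. Then $(\sum_j4^{-j}\ell_j^2)^{1/2}$ comes
from a proper action on an $\ell^2$-product of complete
$\mathrm{CAT}(0)$ spaces, which is excluded. So there is $j$ such that
every $\ell\in\mathscr L$ is less than $4^j$ on an infinite set. By
compactness, we can inductively choose disjoint finite sets $F_n$ with
$\min_{F_n}\ell<4^j$ for all $\ell\in\mathscr L$.

Let $G$ be given by Theorem \ref{transfer}. After rescaling, any action
of $G$ on a complete $\mathrm{CAT}(0)$ space restricts to give an element
of $\mathscr L$. So it has bounded orbits, hence a fixed point
\cite[II.2.8]{BH}.~$\blacksquare$

\begin{que}
Is there an infinite finitely presented group satisfying 1) of Theorem
\ref{main}? Does $2V$ satisfy it?
\end{que}

\end{document}
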